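\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{thmm}[lemm]{Theorem}
\newtheorem{corr}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{remk}[lemm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Interior Lipschitz Estimates and Sharp Convergence Rates in Rough Perforated Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove large-scale interior Lipschitz estimates for the system of linear elasticity in a connected periodic open set with traction-free holes. The only geometric assumption is that the set of non-Lipschitz boundary points has no unbounded component. The holes may be irregular, may accumulate, and may be unbounded. In the plane the assumption always holds. In every higher dimension the estimate can fail when the non-Lipschitz points lie on a periodic family of lines. Under the same assumption, and away from these points, we prove the convergence rate $O(\e)$ in $L^{2d/(d-1)}$ for Lipschitz domains and $H^1$ boundary data. This removes the logarithmic loss from the known rates even when there are no holes.
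\end{abstract}

\section{Introduction}

This paper has two aims. The first is to find out how much must be assumed about the holes for the interior Lipschitz estimate of Russell~\cite{Russell} to hold. The second is to determine the exact order of the homogenization error in Lipschitz domains. Let $d\ge2$, and let $\omega\subseteq\R^d$ be a nonempty connected periodic open set, where \emph{periodic} always means invariant under $\Z^d$. We study
\[
\cL_\e=-\operatorname{div}(A^\e\nabla)\quad\text{in }\e\omega,\qquad A^\e(x)=A(x/\e).
\]
The tensor $A=\{a_{ij}^{\alpha\beta}\}$ is real, measurable and periodic, and for $y\in\omega$ and symmetric matrices $M$ it satisfies
\begin{equation}\label{ell}
a_{ij}^{\alpha\beta}=a_{ji}^{\beta\alpha}=a_{\alpha j}^{i\beta},\qquad
\kappa_1|M|^2\le A(y)M\cdot M\le\kappa_2|M|^2,
\end{equation}
with $\kappa_1,\kappa_2>0$. Repeated indices are summed.

Let $e(u)$ be the symmetric part of $\nabla u$. For an open set $U$, put
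\[
\V(U)=\{u\in H^1_{\rm loc}(U;\R^d):e(u)\in L^2(U)\}.
\]
If $B$ is a ball or a cube, we call $u\in\V(B\cap\e\omega)$ a \emph{solution in $B$} when
\begin{equation}\label{weak}
\int_{B\cap\e\omega}A^\e e(u)\cdot e(w)=0
\end{equation}
for all $w\in\V(B\cap\e\omega)$ that vanish near $\dd B$. This is the weak form of $\cL_\e u=0$ with zero traction on $B\cap\dd(\e\omega)$. One may replace $\V$ by $H^1$, for both $u$ and $w$, without changing any proof below.

A point of $\R^d$ is \emph{regular} if it has a neighborhood $U$ such that $U\cap\omega$ is covered by finitely many bounded Lipschitz domains contained in $\omega$. The other points form a closed periodic set $\Sigma\subset\dd\omega$. Our geometric hypothesis is
\begin{equation}\label{H}
\text{every connected component of $\Sigma$ is bounded.}\tag{H}
\end{equation}
It holds in each of the following cases.
\begin{enumerate}
\item[(a)] $\omega$ is Lipschitz, so that $\Sigma=\emptyset$. The holes may be unbounded, as in a lattice of beams or an open-cell foam.
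\item[(b)] Every component of $\R^d\setminus\omega$ is bounded. No regularity or separation is required, so cusps, cracks and infinitely many holes per cell are allowed.
\item[(c)] $d=2$, with no condition at all (Lemma~\ref{planar}).
\end{enumerate}

Throughout, $K$ denotes a closed periodic set disjoint from $\Sigma$. In case (a) we may take $K=\R^d$. We write $\Delta_{\e,j}u=u(\cdot+\e e_j)-u$, use multi-index notation $\Delta_\e^\gamma$ for iterated differences, and set $\fint_{B(x_0,r)\cap E}=r^{-d}\int_{B(x_0,r)\cap E}$.

\begin{thmm}\label{thmLip}
Assume~\eqref{H}, and let $u_\e$ be a solution in $B(x_0,R)$. For $\e\le r\le R$,
\begin{align}
\fint_{B(x_0,r)\cap\e\omega}|e(u_\e)|^2&\le C\fint_{B(x_0,R)\cap\e\omega}|e(u_\e)|^2,\label{lipe}\\
\fint_{B(x_0,r)\cap\e(\omega\cap K)}|\nabla u_\e|^2&\le C_K\fint_{B(x_0,R)\cap\e\omega}|\nabla u_\e|^2.\label{lipg}
\end{align}
If $\e\le r\le R/2$ and $1\le m=|\gamma|\le R/(C\e)$, then
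\begin{equation}\label{anal}
\fint_{B(x_0,r)\cap\e\omega}|e(\Delta_\e^\gamma u_\e)|^2\le\Big(\frac{Cm\e}{R}\Big)^{2m}\fint_{B(x_0,R)\cap\e\omega}|e(u_\e)|^2.
\end{equation}
Here $C$ depends only on $d,\omega,\kappa_1,\kappa_2$, and $C_K$ depends also on $K$.
\end{thmm}

Russell's theorem \cite[Theorem 1.1]{Russell} is~\eqref{lipg} with $K=\R^d$, for Lipschitz $\omega$ with bounded and separated holes. Estimate~\eqref{anal} is a large-scale analyticity bound. In the plane, Theorem~\ref{thmLip} applies to every connected periodic open set. In higher dimensions this is no longer so, and one line of bad points per period is enough to destroy the estimate.

\begin{thmm}\label{thmCex}
Let $d\ge3$ and let $A$ be constant. There is a connected periodic open set $\omega$ with $\Sigma\subset\R\times\Z^{d-1}$ that has the following property. For $\e=1$ and every $R\ge1$, there are a point $x_0$ and an $H^1$ solution $u$ in $B(x_0,R)$ with $\nabla u=e(u)$ and
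\[
\fint_{B(x_0,1)\cap\omega}|\nabla u|^2\ge\frac{R^{d-1}}2\fint_{B(x_0,R)\cap\omega}|\nabla u|^2>0.
\]
\end{thmm}

Bounded holes may also be filled with an arbitrary material, at no cost in the constant.

\begin{thmm}\label{thmFill}
Let $Z$ be a closed periodic set with bounded components and $\Sigma\subset Z\subset\R^d\setminus\omega$. Let $\omega'$ be a periodic open set with $\omega\subset\omega'\subset\omega\cup Z$. Extend $A$ to $\omega'$ as any measurable, periodic, nonnegative tensor with the symmetries in~\eqref{ell}. Define solutions by~\eqref{weak} on $\e\omega'$, with $u$ and $w$ locally in $H^1$ and of finite energy.

Then~\eqref{lipe} and~\eqref{anal} hold with $\omega'$ in place of $\omega$ and $A^\e e(\cdot)\cdot e(\cdot)$ in place of $|e(\cdot)|^2$. The constant depends only on $d,\omega,Z,\kappa_1,\kappa_2$. The same is true if the strains of $u$ and $w$ are constrained, on $\e(\omega'\setminus\omega)$, to lie in a periodic family of subspaces $V(x/\e)$, as for rigid or incompressible inclusions.
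\end{thmm}

Theorem~\ref{thmLip} gives a Liouville property of every order. The corrector $\chi$ is defined in Section~\ref{sec2}.

\begin{corr}\label{corLiou}
Assume~\eqref{H}. Let $\e=1$, let $u$ be a solution in every ball, and suppose that for an integer $n\ge0$,
\[
\liminf_{R\to\infty}R^{-n-1}\Big(\fint_{B(0,R)\cap\omega}|u|^2\Big)^{1/2}=0.
\]
Then $u=\sum_{|\gamma|\le n}x^\gamma u_\gamma(x)$ with periodic $u_\gamma$. If $n=0$, then $u$ is constant. If $n=1$, then $u=Mx+\chi M+c$ for a matrix $M$ and a vector $c$.
\end{corr}

Without holes, uniform Lipschitz estimates go back to Avellaneda and Lin~\cite{AL}, and Liouville theorems of all orders to~\cite{AL2}. Russell treated elasticity with holes by the approximation scheme of Armstrong and Smart~\cite{AS}, in the form given in~\cite{Shen17}. Shen~\cite{Shen21} made the estimate uniform in the contrast between matrix and inclusions. Boundary versions are due to Wang, Xu and Zhao~\cite{WXZ} and to Fu and Jing~\cite{FJ}. In \cite{Russell,Shen21,WXZ,FJ} the holes or inclusions are bounded, Lipschitz and separated, and the proofs use extension operators. Rigid inclusions and Lam\'e--Stokes composites are studied in the recent papers~\cite{LD,Wang}. Qualitative homogenization on general connected periodic open sets goes back to Zhikov~\cite{Zhikov}.

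Our proof of Theorem~\ref{thmLip} follows the finite difference method of Armstrong, Kuusi and Smart~\cite{AKS}, which Shen adapted to elasticity in~\cite{Shen21}. What we add is a way to run it without looking at the bad part of the medium. Hypothesis~\eqref{H} yields cut-off functions that are locally constant near $\Sigma$, and an interpolation of local rigid motions replaces the extension operator. In particular, the Caccioppoli inequality of Lemma~\ref{cacc} is uniform for stiff inclusions, where~\cite{Shen21} has an additional error term.

We turn to convergence rates. Let $\Omega$ be a bounded Lipschitz domain and $\Omega_\e=\Omega\cap\e\omega$. Consider
\begin{equation}\label{bvp}
\begin{cases}
\cL_\e u_\e=F&\text{in }\Omega_\e,\\
n\cdot A^\e\nabla u_\e=0&\text{on }\Omega\cap\dd(\e\omega),\\
u_\e=f&\text{on }\dd\Omega\cap\e\omega,
\end{cases}
\qquad\quad
\begin{cases}
\cL_0u_0=F&\text{in }\Omega,\\
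u_0=f&\text{on }\dd\Omega.
\end{cases}
\end{equation}
The weak formulation and the homogenized operator $\cL_0$ are given in Section~\ref{sec2}. The holes may meet $\dd\Omega$ in any way. From now on,
\[
p=\frac{2d}{d+1},\qquad q=\frac{2d}{d-1}.
\]

\begin{thmm}\label{thmRate}
Assume~\eqref{H} and $0<\e\le1$. Let $f\in H^1(\dd\Omega;\R^d)$, and let $F\in L^p(\Omega;\R^d)$ vanish outside $\Omega_\e\cap\e K$. Then
\begin{equation}\label{rate}
\|u_\e-u_0\|_{L^q(\Omega_\e\cap\e K)}\le C\e\big\{\|f\|_{H^1(\dd\Omega)}+\|F\|_{L^p(\Omega)}\big\}.
\end{equation}
Moreover, if $g$ is the regularization of $\nabla u_0$ defined in~\eqref{defg}, then
\begin{equation}\label{rateH}
\|e(u_\e-u_0-\e\chi^\e g)\|_{L^2(\Omega_\e)}\le C\e^{1/2}\big\{\|f\|_{H^1(\dd\Omega)}+\|F\|_{L^p(\Omega)}\big\}.
\end{equation}
The constant depends only on $d,\Omega,\omega,K,\kappa_1,\kappa_2$.
\end{thmm}

For Lipschitz $\omega$, estimate~\eqref{rate} holds on all of $\Omega_\e$, and its order is optimal (Remark~\ref{optimal}). Estimate~\eqref{rateH} extends the energy rate of \cite[Theorem 1.4]{Russell}, which gives only $O(\e^{1/2})$ for $u_\e-u_0$. With Russell's geometry, Wang, Xu and Zhao~\cite{WXZ} obtained $O(\e^{5/6}\ln^{2/3}(1/\e))$ in $L^2$ for Lipschitz $\Omega$. For $C^{1,\eta}$ domains they obtained $O(\e^{1-\tau/2}\ln^{1/2}(1/\e))$ in $L^{2d/(d-1-\tau)}$, $0<\tau<1$.

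To our knowledge,~\eqref{rate} is new even for $\omega=\R^d$. In that case the $L^2$ rates of Kenig, Lin and Shen~\cite{KLS} and of Xu~\cite{Xu} in Lipschitz domains contain a logarithmic factor, and Shen's $O(\e)$ bound~\cite{Shen17} requires $u_0\in H^2(\Omega)$. The optimal rate in Lipschitz domains is recorded as an open problem in \cite[Section 3]{Zhuge}.

We use duality, as in \cite{Suslina,Shen17,Xu}, and a band-limited smoothing operator, as in~\cite{BS}. The logarithm comes from integrals of the form $\int\nabla^2u_0\,\nabla v$, where $v$ solves the dual homogenized problem. These need not converge absolutely. We bound them by writing them as singular integrals on $\dd\Omega$. The resulting Lemma~\ref{bilinear} is related to Dahlberg's bilinear estimate for harmonic functions~\cite{Dahlberg}.

Two questions are left open. Theorem~\ref{thmCex} shows that~\eqref{H} cannot be dropped, but we do not characterize the sets for which~\eqref{lipe} holds when $d\ge3$. Also, near $\Sigma$, where Korn's inequality may fail, we control the strain but not the full gradient.

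Section~\ref{sec2} contains the geometric lemmas and the correctors. Theorem~\ref{thmRate} is proved in Section~\ref{sec3}. Section~\ref{sec4}, which does not depend on Section~\ref{sec3}, contains the proofs of the other results.

\section{Notation and Preliminaries}\label{sec2}

Let $Q_t=(-t,t)^d$, $Q=Q_{1/2}$, $\Delta_j=\Delta_{1,j}$ and $h^\e=h(\cdot/\e)$. Let $\delta(x)=\dist(x,\dd\Omega)$ and $\cO_t=\{x\in\Omega:\delta(x)<t\}$. A rigid motion is a map $Wx+c$ with $W$ skew-symmetric.

\begin{lemm}\label{planar}
If $d=2$, then every component of $\R^2\setminus\omega$ is bounded.
\end{lemm}

\begin{proof}
Fix $y\in\omega$ and paths in $\omega$ from $y$ to $y+e_1$ and to $y+e_2$. Their integer translates can be joined into a loop in $\omega$ that follows $\dd(y+Q_n)$ at a distance bounded independently of $n$. Let $x\notin\omega$. For large $n$ the loop is homotopic to $\dd(y+Q_n)$ in $\R^2\setminus\{x\}$, so it winds once around $x$. Hence $x$ lies in a bounded component of the complement of the loop.
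\end{proof}

From here on we assume~\eqref{H}, except in the proof of Theorem~\ref{thmCex}. The set $Z$ is as in Theorem~\ref{thmFill}. For the other results we take $Z=\Sigma$.

\begin{lemm}\label{partition}
There is a nonnegative $\psi\in C_0^\infty(\R^d)$ such that $\supp(\nabla\psi)\cap Z=\emptyset$ and the translates $\psi_z=\psi(\cdot-z)$ satisfy $\sum_{z\in\Z^d}\psi_z=1$.
\end{lemm}

\begin{proof}
Each component of $Z$ is a compact subset of some open ball $B$, and is a component of the compact set $Z\cap\overline B$. It is therefore the intersection of its closed and open neighborhoods in $Z\cap\overline B$. By compactness one of these misses $\dd B$, and is then compact and open in $Z$.

A finite union of such sets gives a compact set $Z_0$, open in $Z$, which contains $Z\cap[0,1]^d$. The closed set $Z\setminus Z_0$ is disjoint from $Z_0\cup[0,1]^d$. Choose a nonnegative $\phi\in C_0^\infty(\R^d)$ equal to $1$ near $Z_0\cup[0,1]^d$ and to $0$ near $Z\setminus Z_0$. All integer translates of $\phi$ are locally constant near $Z$, and their sum is at least $1$. Take $\psi=\phi/\sum_z\phi(\cdot-z)$.
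\end{proof}

A \emph{patch} is a connected finite union of bounded Lipschitz domains contained in $\omega$. On a bounded Lipschitz domain $D$, the second Korn inequality \cite{DL,OSY} and the Sobolev inequality give
\begin{equation}\label{korn}
\|u-\rho\|_{H^1(D)}+\|u-\rho\|_{L^q(D)}\le C\|e(u)\|_{L^2(D)},\qquad u\in\V(D),
\end{equation}
where $\rho$ is the $L^2(D)$ projection of $u$ onto the rigid motions. Comparing rigid motions on overlaps shows that~\eqref{korn} holds on every patch.

If $E$ is compact and disjoint from $\Sigma$, then $E\cap\omega$ lies in a patch. Indeed, it is covered by finitely many Lipschitz subdomains of $\omega$, and these can be joined by chains of balls because $\omega$ is connected. We may therefore fix a ball $B_0$ and a patch $D$ such that
\begin{equation}\label{patch}
\omega\cap\big(\supp(\nabla\psi)\cup(K\cap\overline{Q_1})\big)\subset D,\qquad
B_0\cup\bigcup_{j=1}^d(B_0+e_j)\subset D.
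\end{equation}
In statements that do not involve $K$ we take $K=\emptyset$. Fix an integer $L\ge1$ with $\supp\psi\cup\overline D\subset Q_L$, and put
\[
D_z=D+z,\qquad S=\bigcup_{z\in\Z^d}D_z.
\]
Then $\omega\cap K\subset S\subset\omega$. Constants may depend on $d,\kappa_1,\kappa_2,\psi,D$, and on $\Omega$ when it is present.

\begin{lemm}\label{interp}
Let $u\in\V(Q_t\cap\omega)$, where $t\le\infty$. Let $\rho_z$ be the projection of $u$ onto the rigid motions in $L^2(D_z)$, and put $\widetilde u=\sum_{D_z\subset Q_t}\psi_z\rho_z$. If $z+Q_{3L}\subset Q_t$, then
\[
\|e(\widetilde u)\|_{L^2(z+Q_L)}+\|u-\widetilde u\|_{H^1(D_z)}+\|u-\widetilde u\|_{L^q(D_z)}\le C\sum_{|z'-z|_\infty\le2L}\|e(u)\|_{L^2(D_{z'})}.
\]
\end{lemm}

\begin{proof}
The sets $D_z$ and $D_{z+e_j}$ share a translate of $B_0$, on which~\eqref{korn} bounds $\rho_z-\rho_{z+e_j}$. All norms on affine functions are equivalent. Following a lattice path, we obtain for $|z'-z|_\infty\le N$
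\begin{equation}\label{chain}
\|\rho_{z'}-\rho_z\|_{W^{1,\infty}(z+Q_L)}\le C_N\sum_{|z''-z|_\infty\le N}\|e(u)\|_{L^2(D_{z''})}.
\end{equation}
On $z+Q_L$ we have $\widetilde u-\rho_z=\sum_{|z'-z|_\infty\le2L}\psi_{z'}(\rho_{z'}-\rho_z)$. Apply~\eqref{chain} with $N=2L$, and then~\eqref{korn} on $D_z$.
\end{proof}

\begin{lemm}\label{zero}
Let $w\in\V(\e\omega)$ vanish outside $\Omega$. There is $\widetilde w\in C_0^\infty(\Omega;\R^d)$ such that
\[
\|\nabla\widetilde w\|_{L^2(\Omega)}+\e^{-1}\|w-\widetilde w\|_{L^2(\e S)}+\e^{-1/2}\|w-\widetilde w\|_{L^q(\e S)}\le C\|e(w)\|_{L^2(\Omega_\e)}.
\]
\end{lemm}

\begin{proof}
Apply the construction of Lemma~\ref{interp} to $w(\e\,\cdot)$, but discard the terms with $z+Q_L\not\subset\Omega/\e$. The resulting function has compact support in $\Omega/\e$.

Since $\Omega$ is bounded and Lipschitz, there is an $N$, independent of $\e$, such that each discarded $z$ lies within distance $N$ of some $z'$ with $D_{z'}\cap(\Omega/\e)=\emptyset$. Then $\rho_{z'}=0$, so~\eqref{chain} bounds $\psi_z\rho_z$ in $W^{1,\infty}$ by the nearby strain. Thus the estimate of Lemma~\ref{interp} remains true with $2L+N$ in place of $2L$. Sum over $z$, use $\ell^2\subset\ell^q$ and the first Korn inequality for the interpolant, and scale back. The scaling factor for the $L^q$ norm is $\e^{d/q+1-d/2}=\e^{1/2}$.
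\end{proof}

We can now formulate~\eqref{bvp}. The functions in $\V(\e\omega)$ that vanish outside $\Omega$ form a Hilbert space with norm $\|e(w)\|_{L^2}$. To see this, apply~\eqref{korn} on rescaled patches that exhaust $\e\omega$ and contain a ball outside $\Omega$. Let $X$ be any closed subspace containing all those $w$ that vanish outside a compact subset of $\Omega$. The test space of~\cite{Russell} is one such choice. Note that $X$ contains the restrictions of functions in $H_0^1(\Omega;\R^d)$. The solution $u_\e$ is defined by
\[
u_\e-u_0\in X,\qquad a_\e(u_\e,w):=\int_{\Omega_\e}A^\e e(u_\e)\cdot e(w)=\int_{\Omega_\e}F\cdot w\quad(w\in X).
\]
It exists and is unique by Lemma~\ref{zero} and the Lax--Milgram theorem.

For a matrix $M$, let $\chi M$ minimize
\[
\int_{Q\cap\omega}Ae(My+\phi)\cdot e(My+\phi)
\]
among periodic $\phi\in H^1_{\rm loc}(\omega;\R^d)$ with $\int_D\phi=0$. Only the symmetric part of $M$ matters, so suppose $M$ is symmetric. Let $Wy+c$ be the rigid motion that~\eqref{korn} assigns to $u=My+\phi$ on a patch containing $D$. On $B_0$ we have $\Delta_j(u-Wy-c)=(M-W)e_j$. Since $M$ and $W$ are orthogonal,
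\begin{equation}\label{cell}
|M|+|W|\le C\|e(u)\|_{L^2(Q\cap\omega)}.
\end{equation}
By~\eqref{korn} and~\eqref{cell}, the minimizer exists, is unique, and is linear in $M$. They also show that $\chi_S:=\one_S\chi$ belongs to $L^q(Q)$.

Define $P(y)M=e(My+\chi M)$ on $\omega$, and extend $P$ and $A$ by zero. Set
\[
b=AP,\qquad\widehat A=\int_Qb=\int_QP^TAP,\qquad\cL_0=-\operatorname{div}(\widehat A\nabla).
\]
By~\eqref{cell}, $\widehat A$ satisfies~\eqref{ell} with different constants. Testing the cell problem with the periodization of $\phi$ gives
\begin{equation}\label{divfree}
\int_\omega bM\cdot e(\phi)=0\quad\text{for all $\phi\in\V(\omega)$ with bounded support.}
\end{equation}
In particular, $\dd_ib_{ij}^{\alpha\beta}=0$ in $\R^d$. Hence there is a periodic flux corrector $\pi\in H^1(Q)$ with $b_{ij}^{\alpha\beta}-\widehat a_{ij}^{\alpha\beta}=\dd_s\pi_{sij}^{\alpha\beta}$ and $\pi_{sij}^{\alpha\beta}=-\pi_{isj}^{\alpha\beta}$ (see \cite{ShenBook}). By this antisymmetry,
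\begin{equation}\label{flux}
\int_\Omega(b^\e-\widehat A)g\cdot\nabla h=-\e\int_\Omega(\pi_{sij}^{\alpha\beta})^\e\,\dd_sg_j^\beta\,\dd_ih^\alpha
\end{equation}
for $g\in C_0^\infty(\Omega;\R^{d\times d})$ and $h\in H^1(\Omega;\R^d)$.

\section{Convergence Rates}\label{sec3}

We use three classical facts. Let $\sigma$ be the surface measure on $\dd\Omega$.
\begin{enumerate}
\item[(F1)] If $v\in H^1(\Omega;\R^d)$, $\cL_0v=0$, and $v$ has trace $f\in H^1(\dd\Omega)$, then $\nabla v$ has nontangential limits almost everywhere. Its nontangential maximal function has $L^2(\dd\Omega)$ norm at most $C\|f\|_{H^1(\dd\Omega)}$. See \cite{DKV,Gao} and \cite[Chapter 8]{ShenBook}.
\item[(F2)] If $J$ is smooth on $\R^d\setminus\{0\}$, odd, and homogeneous of degree $1-d$, then the operators $\phi\mapsto\int_{|x-y|>\e}J(x-y)\phi(y)\,d\sigma(y)$ are bounded on $L^2(\dd\Omega)$, uniformly in $\e$. See \cite{CMM} and \cite[Chapter 8]{ShenBook}.
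\item[(F3)] Convolution with $|x|^{1-d}$ maps $L^p(\R^d)$ into $L^q(\R^d)$ and into $L^2(\dd\Omega)$, by the Hardy--Littlewood--Sobolev and Sobolev trace inequalities. By duality it maps $L^2(\dd\Omega)$ into $L^q(\R^d)$.
\end{enumerate}

Call $v\in H^1(\Omega;\R^d)$ \emph{normalized} if $\cL_0v=G$ in $\Omega$ and
\[
\|v\|_{H^1(\dd\Omega)}+\|G\|_{L^p(\Omega)}\le1.
\]
In this section $v$ and $v'$ are normalized, and
\[
k=\one_\Omega\nabla v,\qquad k'=\one_\Omega\nabla v'
\]
are regarded as functions on $\R^d$. Fix a real radial Schwartz function $\zeta$ with $\widehat\zeta(\xi)=1$ for $|\xi|\le1/2$ and $\widehat\zeta(\xi)=0$ for $|\xi|\ge1$. Put $\zeta_\e=\e^{-d}\zeta(\cdot/\e)$ and $k_\e=\zeta_\e*k$.

\begin{lemm}\label{repr}
We have $\widehat k=\mathfrak m\,\widehat\mu$. Here the matrix $\mathfrak m(\xi)$ depends only on $\widehat A$ and is smooth for $\xi\ne0$, odd, and homogeneous of degree $-1$. The vector measure $\mu$ has the form $h\,dx+\phi\,d\sigma$, with
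\[
\|h\|_{L^p(\Omega)}+\|\phi\|_{L^2(\dd\Omega)}\le C.
\]
\end{lemm}

\begin{proof}
Let $v_1$ be the convolution of $\one_\Omega G$ with the fundamental solution of $\cL_0$. It is bounded in $W^{2,p}$ near $\overline\Omega$, so its trace is bounded in $H^1(\dd\Omega)$ and the trace of $\nabla v_1$ is bounded in $L^2(\dd\Omega)$. Applying (F1) to $v-v_1$ shows that $\nabla v$ has boundary values bounded in $L^2(\dd\Omega)$. Integrate by parts on domains exhausting $\Omega$, using (F1) to pass to the limit. This gives, in distributions on $\R^d$,
\begin{align*}
\dd_i(\widehat a_{ij}^{\alpha\beta}k_j^\beta)&=-\one_\Omega G^\alpha\,dx-n_i\widehat a_{ij}^{\alpha\beta}\dd_jv^\beta\,d\sigma,\\
\dd_ik_j^\beta-\dd_jk_i^\beta&=-(n_i\dd_jv^\beta-n_j\dd_iv^\beta)\,d\sigma.
\end{align*}
Write this system as $\mathcal D(\dd)k=\mu$. The real symbol $\mathcal D(\xi)$ is linear in $\xi$. It is injective for $\xi\ne0$: the second set of equations forces an element of its kernel to have the form $a\otimes\xi$, and the first set then gives $a=0$ by ellipticity. Take $\mathfrak m=-i(\mathcal D^T\mathcal D)^{-1}\mathcal D^T$.
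\end{proof}

\begin{lemm}\label{besov}
For all $\e,t>0$,
\[
\|k\|_{L^q}\le C,\quad\|k-k_\e\|_{L^2}+\e\|\nabla k_\e\|_{L^2}\le C\e^{1/2},\quad\|k\|_{L^2(\cO_t)}\le Ct^{1/2}.
\]
\end{lemm}

\begin{proof}
The inverse Fourier transform of $\mathfrak m$ is bounded by $C|x|^{1-d}$, so the first estimate follows from (F3).

Young's inequality gives $\|\zeta_t*h\|_{L^2}\le Ct^{-1/2}$. Since $\int|\zeta_t(x-y)|\,d\sigma(y)\le C/t$, the Cauchy--Schwarz inequality gives the same bound for $\zeta_t*(\phi\,d\sigma)$. Hence $\int_{|\xi|\le\lambda}|\widehat\mu|^2\le C\lambda$ for every $\lambda>0$. By Lemma~\ref{repr} and a dyadic sum,
\[
\int_{|\xi|\le\lambda}|\xi|^2|\widehat k|^2\le C\lambda,\qquad\int_{|\xi|>\lambda}|\widehat k|^2\le C\lambda^{-1}.
\]
These imply the second estimate, and also $\|k(\cdot+y)-k\|_{L^2}^2\le C|y|$.

If $x\in\cO_t$, then $|B(x,2t)\setminus\Omega|\ge ct^d$, and $k$ vanishes outside $\Omega$. Therefore
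\[
\int_{\cO_t}|k|^2\le Ct^{-d}\int_{|y|<2t}\|k(\cdot+y)-k\|_{L^2}^2\,dy\le Ct.\qedhere
\]
\end{proof}

The next lemma is the step that removes the logarithm.

\begin{lemm}\label{bilinear}
For every $\e>0$ and $1\le s\le d$,
\[
\Big|\int_{\R^d}\dd_sk_\e\otimes k'_\e\Big|\le C.
\]
\end{lemm}

\begin{proof}
Let $\mu,\mu'$ be the measures of Lemma~\ref{repr} for $k,k'$. By Plancherel's theorem, each entry of the integral is a finite sum of terms
\begin{equation}\label{double}
\iint J_\e(x-y)\,d\mu_a(y)\,d\mu'_c(x),\qquad J_\e=J*\zeta_\e*\zeta_\e.
\end{equation}
Here $\mu_a,\mu'_c$ are scalar components, and $\widehat J$ is an entry of $i\xi_s\,\mathfrak m(\xi)\otimes\mathfrak m(-\xi)$. This symbol is odd and homogeneous of degree $-1$. Hence $J$ is smooth away from the origin, odd, and homogeneous of degree $1-d$. Since $\zeta*\zeta$ is a Schwartz function with integral one,
\[
|J_\e(x)|\le C|x|^{1-d},\qquad|J_\e(x)-J(x)\one_{\{|x|>\e\}}|\le\frac{C\e}{(\e+|x|)^d}.
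\]
Split both measures in~\eqref{double} into volume and surface parts. The three terms containing a volume part are bounded by the first inequality and (F3). For the remaining term, use (F2) for the truncated kernel and Schur's test for the difference. The test applies because
\[
\sup_x\int_{\dd\Omega}\e(\e+|x-y|)^{-d}\,d\sigma(y)\le C.\qedhere
\]
\end{proof}

The corrector need not be square integrable near $\Sigma$, so we make its slowly varying factor locally constant there. The device resembles periodic unfolding~\cite{CDG}. Put
\[
\Theta(y)=\sum_{z\in\Z^d}z\,\psi_z(y),\qquad h^\flat(x)=h\big(\e\Theta(x/\e)\big).
\]
The field $\tau(y)=\Theta(y)-y$ is periodic and bounded by $\ell=\sqrt dL$, and $h^\flat(x)=h(x+\e\tau^\e(x))$. The gradient $\nabla\Theta$ is periodic and bounded, and it vanishes on $\omega\setminus S$ by~\eqref{patch}.

Choose $\eta\in C_0^\infty(\Omega)$ with $0\le\eta\le1$ and $|\nabla\eta|\le C/\e$, equal to $0$ on $\cO_{2\ell\e}$ and to $1$ on $\Omega\setminus\cO_{4\ell\e}$. Define
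\begin{equation}\label{defg}
g=(\eta k_\e)^\flat,\qquad g'=(\eta k'_\e)^\flat.
\end{equation}
These belong to $C_0^\infty(\Omega;\R^{d\times d})$, and their gradients vanish on $\e(\omega\setminus S)$.

\begin{lemm}\label{osc}
We have $\|k-g\|_{L^2}\le C\e^{1/2}$. If $\vartheta$ is a periodic function with mean $\overline\vartheta$, then
\begin{gather}
\|\vartheta^\e g\|_{L^q}\le C\|\vartheta\|_{L^q(Q)},\qquad\|\vartheta^\e\nabla g\|_{L^2}\le C\e^{-1/2}\|\vartheta\|_{L^2(Q)},\label{osc1}\\
\Big|\int(\vartheta^\e-\overline\vartheta)\,g\otimes g'\Big|+\e\Big|\int\vartheta^\e\,\nabla g\otimes g'\Big|\le C\e\|\vartheta\|_{L^1(Q)}.\label{osc2}
\end{gather}
\end{lemm}

\begin{proof}
\emph{Step 1: an exact averaging formula.} Let $h,h'\in L^2(\R^d)$ have Fourier transforms supported in $\{|\xi|\le1/\e\}$. Then $hh'$ is integrable, with spectrum in $\{|\xi|\le2/\e\}$, and $hh'=(hh')*\zeta_{\e/4}$. So the series $\e^d\sum_z(hh')(x+\e z)$ converges absolutely to a continuous function. Since $2<2\pi$, only its zeroth Fourier coefficient can be nonzero, and it equals $\int hh'$ for every $x$. Integrating over one cell gives
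\begin{equation}\label{exact}
\int\vartheta^\e\,(hh')^\flat=\overline\vartheta\int hh'.
\end{equation}
The same holds with $\tau$ replaced by $t\tau$, $0\le t\le1$. By Lemma~\ref{besov} it follows that
\begin{equation}\label{step1}
\int|\vartheta^\e|\,|(\nabla k_\e)^\flat|^2\le C\e^{-1}\|\vartheta\|_{L^1(Q)},\qquad\|k_\e^\flat-k_\e\|_{L^2}\le\e\ell\|\nabla k_\e\|_{L^2}\le C\e^{1/2}.
\end{equation}

\emph{Step 2: the boundary layer.} Let $\Lambda=(\R^d\setminus\Omega)\cup\cO_{6\ell\e}$. Outside $\Lambda$ we have $\eta^\flat=1$ and $(\nabla\eta)^\flat=0$. Put $\varpi_\e(x)=\e^{-d}(1+|x|/\e)^{-d-2}$. As $\tau$ is bounded, H\"older's inequality gives $|k_\e^\flat|^s\le C\varpi_\e*|k|^s$ for $s=2,q$. Summing over cells, we also have
\[
\int_{|x-y|\ge t}|\vartheta^\e(x)|\,\varpi_\e(x-y)\,dx\le C\|\vartheta\|_{L^1(Q)}(1+t/\e)^{-2},\qquad t\ge0.
\]
Taking $s=q$ and $t=0$, with $|\vartheta|^q$ in place of $\vartheta$, proves the first estimate in~\eqref{osc1}. Taking $s=2$ and $t=\dist(y,\Lambda)$, and using Lemma~\ref{besov} on the layers $\cO_{2^i\e}$, we get
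\begin{equation}\label{layer}
\int_\Lambda|\vartheta^\e|\,|k_\e^\flat|^2\le C\|\vartheta\|_{L^1(Q)}\int_\Omega\frac{|k|^2}{(1+\delta/\e)^2}\le C\e\|\vartheta\|_{L^1(Q)}.
\end{equation}

\emph{Step 3: conclusion.} The bound on $k-g$ follows from~\eqref{step1}, \eqref{layer} and
\[
k-g=(k-k_\e)+(k_\e-k_\e^\flat)+(1-\eta^\flat)k_\e^\flat.
\]
The chain rule gives $\dd_sg=(\dd_s\Theta_r)^\e(\eta\,\dd_rk_\e+k_\e\,\dd_r\eta)^\flat$. So the second estimate in~\eqref{osc1} also follows from~\eqref{step1} and~\eqref{layer}.

Next,
\[
g\otimes g'=(k_\e\otimes k'_\e)^\flat-\big((1-\eta^2)k_\e\otimes k'_\e\big)^\flat.
\]
Against $\vartheta^\e-\overline\vartheta$, the first term integrates to zero by~\eqref{exact}. The second contributes at most $C\e\|\vartheta\|_{L^1(Q)}$ by~\eqref{layer}.

Finally, after absorbing $\dd_s\Theta_r$ into $\vartheta$, we must integrate $\vartheta^\e$ against
\[
(\dd_rk_\e\otimes k'_\e)^\flat-\big((1-\eta^2)\dd_rk_\e\otimes k'_\e\big)^\flat+\big(\eta\,\dd_r\eta\;k_\e\otimes k'_\e\big)^\flat.
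\]
The first integral is bounded by $C\|\vartheta\|_{L^1(Q)}$, by~\eqref{exact} and Lemma~\ref{bilinear}. The other two are supported in $\Lambda$. By~\eqref{step1}, \eqref{layer} and the Cauchy--Schwarz inequality, they are at most $C\e^{-1/2}\e^{1/2}\|\vartheta\|_{L^1(Q)}$ and $C\e^{-1}\e\|\vartheta\|_{L^1(Q)}$.
\end{proof}

Define the two-scale approximation $Tv=v+\e\chi^\e g$ on $\Omega_\e$. Then $Tv-v\in X$, and
\begin{equation}\label{split}
e(Tv)=P^\e g+Y,\qquad\|Y\|_{L^2(\Omega_\e)}\le C\e^{1/2},
\end{equation}
where $Y$ is the symmetric part of $k-g+\e\chi_S^\e\nabla g$. Also, by~\eqref{osc1},
\begin{equation}\label{small}
\|Tv-v\|_{L^q(\Omega\cap\e S)}\le C\e.
\end{equation}
For $\phi\in\V(\e\omega)$, we may apply the rescaled form of~\eqref{divfree} to the test functions $g_j^\beta\phi$. This gives
\begin{equation}\label{parts}
\int_{\Omega_\e}b^\e g\cdot e(\phi)=-\int_{\e S}(b_{ij}^{\alpha\beta})^\e\,\dd_ig_j^\beta\,\phi^\alpha.
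\end{equation}

\begin{lemm}\label{consist}
If $G=\cL_0v$ vanishes outside $\e S$, then for $w\in X$,
\[
\Big|a_\e(Tv,w)-\int_{\Omega_\e}G\cdot w\Big|\le C\e^{1/2}\|e(w)\|_{L^2(\Omega_\e)}.
\]
\end{lemm}

\begin{proof}
Assume $\|e(w)\|_{L^2}=1$, and take $\widetilde w$ from Lemma~\ref{zero}. By~\eqref{split},
\[
a_\e(Tv,w)=\int b^\e g\cdot e(w-\widetilde w)+\int b^\e g\cdot\nabla\widetilde w+O(\e^{1/2}).
\]
By~\eqref{parts} and~\eqref{osc1}, the first integral is $O(\e^{-1/2}\cdot\e)$. By~\eqref{flux} and Lemma~\ref{osc}, the second is
\[
\int\widehat Ag\cdot\nabla\widetilde w+O(\e^{1/2})=\int\widehat Ak\cdot\nabla\widetilde w+O(\e^{1/2})=\int G\cdot\widetilde w+O(\e^{1/2}).
\]
It remains to note that $|\int G\cdot(\widetilde w-w)|\le\|G\|_{L^p}\|w-\widetilde w\|_{L^q(\e S)}\le C\e^{1/2}$.
\end{proof}

When the test function is itself a two-scale approximation, the error is smaller.

\begin{lemm}\label{energy}
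For normalized $v$ and $v'$,
\[
\Big|a_\e(Tv,Tv')-\int_\Omega\widehat A\nabla v\cdot\nabla v'\Big|\le C\e.
\]
\end{lemm}

\begin{proof}
Use~\eqref{split} for both functions. The product of the two remainders contributes $O(\e)$, so
\begin{equation}\label{three}
a_\e(Tv,Tv')=\int b^\e g\cdot e(Tv')+\int b^\e g'\cdot e(Tv)-\int(P^TAP)^\e g\cdot g'+O(\e).
\end{equation}
The tensor $P^TAP$ is in $L^1(Q)$ and has mean $\widehat A$. By~\eqref{osc2}, the third integral is $\int\widehat Ag\cdot g'+O(\e)$.

For the first integral, apply~\eqref{flux} with $h=v'$ and~\eqref{parts} with $\phi=\e\chi^\e g'$. Suppressing the indices in the contractions, we obtain
\begin{align*}
\int b^\e g\cdot e(Tv')=\int\widehat Ag\cdot k'&-\e\int\pi^\e\,\nabla g\,(k'-g')\\
&-\e\int\pi^\e\,\nabla g\,g'-\e\int b^\e\chi_S^\e\,\nabla g\,g'.
\end{align*}
The second term on the right is $O(\e\cdot\e^{-1/2}\cdot\e^{1/2})$ by Lemma~\ref{osc}. The last two are $O(\e)$ by~\eqref{osc2}, because $\pi$ and $b\otimes\chi_S$ belong to $L^1(Q)$. The second integral in~\eqref{three} is treated in the same way. Thus, up to $O(\e)$, $a_\e(Tv,Tv')$ equals
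\[
\int\big(\widehat Ag\cdot k'+\widehat Ag'\cdot k-\widehat Ag\cdot g'\big)=\int\widehat Ak\cdot k'-\int\widehat A(k-g)\cdot(k'-g').
\]
The last integral is $O(\e)$ by Lemma~\ref{osc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRate}]
We may assume that $u_0$ is normalized. Let $r_\e=u_\e-Tu_0\in X$. Lemma~\ref{consist} gives
\[
a_\e(r_\e,r_\e)=\int F\cdot r_\e-a_\e(Tu_0,r_\e)\le C\e^{1/2}\|e(r_\e)\|_{L^2(\Omega_\e)},
\]
which proves~\eqref{rateH}.

Now let $G$ vanish outside $\Omega_\e\cap\e K$, with $\|G\|_{L^p}\le1$, and let $v\in H_0^1(\Omega;\R^d)$ solve $\cL_0v=G$. Then $v$ is normalized and $Tv\in X$. We use, in turn, Lemma~\ref{consist} with~\eqref{rateH}, the equation for $u_\e$, and Lemma~\ref{energy} with~\eqref{small}:
\begin{align*}
\int G\cdot r_\e&=a_\e(Tv,r_\e)+O(\e)\\
&=\int F\cdot Tv-a_\e(Tu_0,Tv)+O(\e)\\
&=\int_\Omega F\cdot v-\int_\Omega\widehat A\nabla u_0\cdot\nabla v+O(\e).
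\end{align*}
The two integrals cancel by the equation for $u_0$. By duality, $\|r_\e\|_{L^q(\Omega_\e\cap\e K)}\le C\e$. Estimate~\eqref{small} for $u_0$ completes the proof.
\end{proof}

\begin{remk}
Let $\Sigma=\emptyset$, and let $F$ be given on all of $\Omega$. In Theorem~\ref{thmRate} the homogenized force is then $\one_\omega^\e F$. It may be replaced by the usual force $|Q\cap\omega|F$, provided $\|\delta\nabla F\|_{L^p(\Omega)}$ is added inside the braces in~\eqref{rate}.

To see this, write $\one_\omega-|Q\cap\omega|=\operatorname{div}\Phi$ with $\Phi$ bounded and periodic. Let $\|G\|_{L^p(\Omega)}\le1$, and let $v\in H_0^1$ solve $\cL_0v=G$. Lemma~\ref{besov} and Hardy's inequality give $\|\nabla v\|_{L^q}+\|v/\delta\|_{L^q}\le C$. The difference of the two homogenized solutions, integrated against $G$, is
\[
-\e\int_\Omega\Phi^\e\cdot\nabla(F\cdot v)=O\big(\e\|F\|_{L^p}+\e\|\delta\nabla F\|_{L^p}\big).
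\]
\end{remk}

\begin{remk}\label{optimal}
The order $\e$ is optimal. Let $\Sigma=\emptyset$, $K=\R^d$, $F=0$ and $f=Mx$, where $\chi M\not\equiv0$. Then $u_0=Mx$, and $\phi=u_\e-Mx-\e\chi^\e M$ is a solution in every ball in $\Omega$, with $\|\phi\|_{L^2(\Omega_\e)}\le C\e$. Lemma~\ref{cacc} below gives $\|e(\phi)\|_{L^2(B\cap\e\omega)}\le C\e$ for a fixed small ball $B\Subset\Omega$. On the patches $\e D_z\subset B$, inequality~\eqref{korn} therefore approximates $\phi$ by rigid motions, with total $L^2$ error $O(\e^2)$. But $\chi M$ is periodic, nonzero and of mean zero on $D$, so it is not rigid on $D$. Hence $\|u_\e-u_0\|_{L^2(\Omega_\e)}\ge c\e$ for small $\e$.
\end{remk}

\section{Interior Lipschitz Estimate}\label{sec4}

By scaling we take $\e=1$. We work in the setting of Theorem~\ref{thmFill}, which reduces to that of Theorem~\ref{thmLip} when $Z=\Sigma$ and $\omega'=\omega$. Put
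\[
\E(u,t)=\Big(\int_{Q_t\cap\omega'}Ae(u)\cdot e(u)\Big)^{1/2}.
\]
Solutions form a linear space containing the rigid motions, and integer translates of solutions are solutions in the translated cubes. The equation is otherwise used only in the following Caccioppoli inequality. Its right side involves only the good set $S$.

\begin{lemm}\label{cacc}
Let $u$ be a solution in $Q_t$, and let $0<s\le t-4L$. Then
\[
\E(u,s)^2\le\frac C{(t-s)^2}\sum_{z\in\Z^d\cap Q_{t-L}}\|u\|_{L^2(D_z)}^2.
\]
\end{lemm}

\begin{proof}
Choose a Lipschitz function $\phi$ with $0\le\phi\le1$ and $|\nabla\phi|\le C/(t-s)$, equal to $1$ on $Q_{s+L}$ and to $0$ outside $Q_{t-L}$. Set $\varphi=\sum_z\phi(z)\psi_z$. Then $\varphi\in C_0^\infty(Q_t)$ and $\varphi=1$ on $Q_s$. Moreover,
\[
\nabla\varphi(x)=\sum_z\phi(z)\nabla\psi_z(x)=\sum_z\big(\phi(z)-\phi(x)\big)\nabla\psi_z(x).
\]
The second expression shows that $|\nabla\varphi|\le C/(t-s)$. By Lemma~\ref{partition} and~\eqref{patch}, the first shows that $\nabla\varphi=0$ at every point of $\omega'$ outside the sets $D_z$, $z\in Q_{t-L}$. On these sets~\eqref{ell} holds, and $u\in L^2$ by~\eqref{korn}.

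It follows that $\varphi^2u$ is an admissible test function. It also satisfies any constraint imposed on $\omega'\setminus\omega$, since $e(\varphi^2u)=\varphi^2e(u)$ there. The equation and the Cauchy--Schwarz inequality give
\[
\int\varphi^2Ae(u)\cdot e(u)=-2\int\varphi\,Ae(u)\cdot(u\otimes\nabla\varphi)\le\frac12\int\varphi^2Ae(u)\cdot e(u)+C\int|\nabla\varphi|^2|u|^2.
\]
Absorbing the first term on the right proves the lemma.
\end{proof}

\begin{lemm}\label{diff}
Let $u$ be a solution in $Q_t$, and let $0<s\le t-10L$. Then
\[
\E(\Delta_ju,s)\le\frac C{t-s}\,\E(u,t).
\]
\end{lemm}

\begin{proof}
Let $\widetilde u$ be as in Lemma~\ref{interp}. Summing that lemma over $z\in Q_{t-3L}$ gives
\[
\|e(\widetilde u)\|_{L^2(Q_{t-3L})}^2+\sum_{z\in Q_{t-3L}}\|u-\widetilde u\|_{L^2(D_z)}^2\le C\E(u,t)^2.
\]
Korn's inequality on a cube is scale invariant. So there is a skew-symmetric $W$ with $\|\nabla\widetilde u-W\|_{L^2(Q_{t-3L})}\le C\E(u,t)$. The function
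\[
h=\Delta_ju-We_j=\Delta_j(u-\widetilde u)+\Delta_j(\widetilde u-Wx)
\]
is a solution in $Q_{t-5L}$. For $z\in Q_{t-6L}$,
\[
\|h\|_{L^2(D_z)}\le\|u-\widetilde u\|_{L^2(D_z)}+\|u-\widetilde u\|_{L^2(D_{z+e_j})}+\|\nabla\widetilde u-W\|_{L^2(z+Q_{2L})}.
\]
Hence $\sum_{z\in Q_{t-6L}}\|h\|_{L^2(D_z)}^2\le C\E(u,t)^2$. Apply Lemma~\ref{cacc} to $h$ in $Q_{t-5L}$, noting that $e(h)=e(\Delta_ju)$ and $t-5L-s\ge(t-s)/2\ge5L$.
\end{proof}

We write $\Delta^\gamma=\Delta_1^{\gamma_1}\cdots\Delta_d^{\gamma_d}$ and use the convention $0^0=1$.

\begin{lemm}\label{point}
Let $u$ be a solution in $Q_t$, let $m=|\gamma|\ge0$, and suppose $t\ge40Ld(m+1)$. Then
\[
\E(\Delta^\gamma u,1)\le C\Big(\frac{Cm}t\Big)^mt^{-d/2}\,\E(u,t).
\]
\end{lemm}

\begin{proof}
Apply Lemma~\ref{diff} in $m$ equal steps from $t$ to $t/2$. This gives
\begin{equation}\label{iter}
\E(\Delta^\gamma u,t/2)\le(Cm/t)^m\E(u,t)\qquad\text{if }t\ge20Lm.
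\end{equation}

Any sequence $U$ with values in a normed space satisfies
\[
\|U(0)\|\le\frac1n\sum_{i=0}^{n-1}\big(\|U(i)\|+n\|U(i+1)-U(i)\|\big).
\]
Take $n=\lfloor t/2\rfloor$, and apply this in each coordinate to the sequence
\[
U(z)=A^{1/2}e(u)(\cdot+z)\in L^2(Q_1\cap\omega').
\]
By periodicity of $A$ and the Cauchy--Schwarz inequality,
\begin{align*}
\E(u,1)&\le\sum_{\beta\in\{0,1\}^d}n^{|\beta|-d}\sum_{z\in\{0,\dots,n-1\}^d}\|\Delta^\beta U(z)\|\\
&\le C\sum_{\beta\in\{0,1\}^d}t^{|\beta|-d/2}\,\E(\Delta^\beta u,t/2).
\end{align*}
By~\eqref{iter}, $\E(u,1)\le Ct^{-d/2}\E(u,t)$ whenever $t\ge20Ld$. Apply this last inequality to $\Delta^\gamma u$ in $Q_{t/2}$, and use~\eqref{iter} once more.
\end{proof}

To pass from the strain to the gradient we use a discrete form of the identity that expresses second derivatives of $u$ through first derivatives of $e(u)$. Let $D^*=D\cup\bigcup_j(D+e_j)$, which is a patch.

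\begin{lemm}\label{dkorn}
For $u\in\V(Q_{L+2}\cap\omega)$,
\[
\sum_{j=1}^d\|\nabla\Delta_ju\|_{L^2(D)}\le C\sum_{j=1}^d\|e(\Delta_ju)\|_{L^2(D^*)}.
\]
\end{lemm}

\begin{proof}
Let $I$ be the sum on the right. By~\eqref{korn} there are rigid motions $W^jx+c^j$ within $CI$ of $\Delta_ju$ in $H^1(D^*)$. Hence $\|\Delta_k\Delta_ju-W^je_k\|_{L^2(D)}\le CI$. Since differences commute, $|W^je_k-W^ke_j|\le CI$.

Put $w_{ijk}=e_i\cdot W^je_k$, and write $\approx$ for equality up to $CI$. Then $w_{ijk}=-w_{kji}$ and $w_{ijk}\approx w_{ikj}$, so
\[
w_{ijk}\approx w_{ikj}=-w_{jki}\approx-w_{jik}=w_{kij}\approx w_{kji}=-w_{ijk}.
\]
Thus $|W^j|\le CI$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmLip} and~\ref{thmFill}]
Estimates~\eqref{lipe} and~\eqref{lipg} are trivial if $r>R/2$ or if $R$ is bounded. So let $1\le r\le R/2$ with $R$ large, and put $t=R/(4\sqrt d)$. The ball $B(x_0,r)$ meets at most $Cr^d$ cubes $z+Q_1$ with $z\in\Z^d$. They cover it, and for each of them $z+Q_t\subset B(x_0,R)$. Apply Lemma~\ref{point} at each such $z$, square, and sum. This proves~\eqref{lipe}, \eqref{anal} and Theorem~\ref{thmFill}.

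Now let $\omega'=\omega$. Since $\omega\cap K\cap Q_1\subset D$, the same covering reduces~\eqref{lipg} to
\begin{equation}\label{last}
\|\nabla u\|_{L^2(D)}\le Ct^{-d/2}\|\nabla u\|_{L^2(Q_t\cap\omega)}
\end{equation}
for solutions in $Q_t$ with $t$ large. Lemma~\ref{dkorn} and Lemma~\ref{point} with $m=1$ give
\[
\|\nabla\Delta_ju\|_{L^2(D_z)}\le Ct^{-1-d/2}\,\E(u,t),\qquad z\in\Z^d\cap Q_{t/4}.
\]
Each such $z$ is joined to $0$ by a lattice path in $Q_{t/4}$ of length at most $Ct$. Therefore
\[
\|\nabla u\|_{L^2(D)}\le\|\nabla u\|_{L^2(D_z)}+Ct^{-d/2}\,\E(u,t).
\]
Squaring and averaging over $z$ proves~\eqref{last}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corLiou}]
By Lemma~\ref{cacc}, $t^{-d/2}\E(u,t)=o(t^n)$ along a sequence $t\to\infty$. Applying Lemma~\ref{point} at each lattice point gives $e(\Delta^\gamma u)=0$ for $|\gamma|=n$. As $\omega$ is connected, these differences are rigid motions. If $n=0$, the growth condition forces $u$ to be constant.

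If $n\ge1$, apply Lemma~\ref{dkorn} to the differences of $u$ of order $n-1$. It shows that the differences of order $n$ are constant. Thus, for almost every $y\in\omega$, the map $z\mapsto u(y+z)$ is a polynomial of degree at most $n$ on $\Z^d$. Expanding it in powers of $x=y+z$ gives the stated form.

If $n=1$, define $M$ by $Me_j=\Delta_ju$. Then $u-Mx-\chi M$ is a periodic solution. By Lemma~\ref{cacc} its energy in $Q_t$ is $O(t^{d-2})$, so by periodicity its strain vanishes. A periodic rigid motion is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCex}]
We cut straight channels out of $\R^d$ and attach long thin rods to their walls at small angles. Write $x=(x_1,x')$, and put
\[
\Pi=[-\tfrac14,\tfrac14]^{d-2}\times[0,\tfrac12],\qquad\omega_0=\{x:x'\notin\Pi+\Z^{d-1}\}.
\]
The open set $\omega_0$ is connected because $d\ge3$. For $k\ge3$, let $U_k$ be the open $s_k$-neighborhood, with $s_k=4^{-k}/10$, of the segment
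\[
\gamma_k(t)=2^{-k}e_2+t(e_1+4^{-k}e_d),\qquad0\le t\le2k.
\]
Define
\[
\omega=\omega_0\cup\bigcup_{k\ge3}\bigcup_{z\in\Z^d}(U_k+z).
\]
Each $U_k$ meets $\omega_0$ near $\gamma_k(0)$, so $\omega$ is connected. The rods accumulate only on $\R\times\Z^{d-1}$. Away from these lines $\omega$ is locally a finite union of convex open sets, so $\Sigma\subset\R\times\Z^{d-1}$.

The rods $U_k+z$ are pairwise disjoint. Indeed, different $k$ correspond to disjoint ranges of $x_2$, and different $z'$ correspond to different channels. For $n\ne0$, the axes of $U_k$ and $U_k+ne_1$ are at distance $|n|4^{-k}(1+16^{-k})^{-1/2}>2s_k$.

Given $R\ge1$, take an integer $k\ge R+2$, and let $x_0=\gamma_k(k)$ and $B=B(x_0,R)$. Every point of $U_k\cap B$ lies within $s_k$ of some $\gamma_k(t)$ with $1<t<2k-1$. In particular it lies in the open channel. Thus $U_k\cap B$ is a component of $\omega\cap B$, and it is the intersection of $B$ with a circular cylinder whose axis passes through $x_0$.

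Let $\nu$ be the unit direction of this axis. By~\eqref{ell} there is a symmetric matrix $M\neq0$ with $AM=\nu\otimes\nu$. Set $u=Mx$ on $U_k\cap B$, and $u=0$ on the rest of $\omega\cap B$. If $w$ is a test function, then
\[
\int_{\omega\cap B}Ae(u)\cdot e(w)=\int_{U_k\cap B}\dd_\nu(\nu\cdot w)=0,
\]
because $w$ vanishes near both ends of each chord parallel to $\nu$. So $u$ is a solution in $B$.

Let $a$ be the area of the cross-section of the cylinder. Then $|U_k\cap B(x_0,1)|\ge a$ and $|U_k\cap B|\le2Ra$. Since $\nabla u=M$ on $U_k\cap B$ and $\nabla u=0$ elsewhere, the asserted inequality follows.
\end{proof}

\end{document}
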